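\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Question}[Theorem]{Question}
\def\demo{\noindent{\bf Proof. }}
\def\CC{{\mathbb C}}
\def\pp{{\mathbb P}}
\def\OO{{\mathcal O}}
\def\II{{\mathcal I}}
\def\LL{{\mathcal L}}
\def\MM{{\mathcal M}}
\def\NN{{\mathcal N}}
\def\FF{{\mathcal F}}
\def\XX{{\mathcal X}}
\def\ww{{\bf w}}
\def\fp{{\mathfrak p}}
\def\fn{{\mathfrak n}}

\begin{document}

\begin{center}
{\Large\sc Arithmetic rank of ideals of projective space curves}\\[3pt]
{\Large\sc and birational maps}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Over an algebraically closed field of characteristic zero, we prove that the ideal of every monomial curve in $\pp^3$, and of every smooth rational quartic, is the radical of an ideal generated by two polynomials. This includes Macaulay's curve $(s^4:s^3t:st^3:t^4)$, for which the result was known only in positive characteristic. The polynomials are not required to be homogeneous, so what is settled for these curves is the affine, and hence the local, set-theoretic complete intersection problem. The main tool is a criterion, valid in any number of variables, under which two equations descend along a weighted blowup. The role of Frobenius is taken over by a torsion divisor on a curve in a weighted projective plane.
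\end{abstract}

\section*{Introduction}

The {\em arithmetic rank} of an ideal $I$ in a Noetherian ring is the least number of elements generating an ideal with the same radical as $I$. When this number equals the codimension, $I$ is called a {\em set-theoretic complete intersection}. For a homogeneous ideal in a polynomial ring, one may or may not insist that the elements be forms. In the first case the question concerns a projective variety, and in the second its affine cone. In this paper arbitrary polynomials are allowed.

The question is closely tied to symbolic powers. Cowsik \cite{Cow} observed that a one-dimensional prime in a regular local ring is a set-theoretic complete intersection if its symbolic Rees algebra is Noetherian. This is one of the reasons for computing such algebras, as Ramos and Simis \cite{RS} did for certain perfect ideals of codimension $2$ by means of birational maps. For the ideal of a curve in $\pp^3$, however, Cowsik's argument gives three local equations, and three are always enough by a theorem of Kneser \cite{Kne}. Getting down to two needs a different method.

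What is known depends sharply on the characteristic. The basic test case is Macaulay's quartic, with prime ideal
$$\fp=(xw-yz,\; y^3-x^2z,\; z^3-yw^2,\; xz^2-y^2w)\subset k[x,y,z,w].$$
In positive characteristic, Hartshorne \cite{Har} showed that $\fp$ has arithmetic rank two, and the same holds for all monomial curves by work of Ferrand \cite{Fer2} and Moh \cite{Moh}. These proofs rest on Frobenius. In characteristic zero, the arithmetically Cohen--Macaulay monomial curves were settled by Robbiano and Valla \cite{RV}. For $\fp$ itself the results have been negative: binomial equations are excluded by Thoma \cite{Tho}, and further restrictions on pairs of surfaces were found by Jaffe \cite{Jaf} and by Hartshorne and Polini \cite{HP1}. Following Hellus, obstructions have also been sought in the local cohomology module $H^2_{\fp}$ (see \cite{HP2}). To our knowledge, the arithmetic rank of $\fp$ in characteristic zero has remained undetermined, even after completing at the origin.

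We prove that it is two. More generally, over an algebraically closed field of characteristic zero, {\em the ideal of every monomial curve in $\pp^3$, and of every smooth rational quartic, has arithmetic rank two}. We do not obtain homogeneous equations. Thus Kronecker's question, whether these curves are intersections of two surfaces in $\pp^3$, stays open. It does follow that a negative answer for them cannot come from the local ring of the vertex with its grading forgotten, nor from the topology of the complement of the cone.

The idea can be seen on Macaulay's curve. Where $x\neq0$, its cone has equations $z-y^3/x^2$ and $y^4-x^3w$. Give $x,y,z,w$ the degrees $7,5,1,0$. The parts of lowest degree are then $z-y^3/x^2$ and $y^4$. They do not involve $w$, and they define a scheme concentrated at one point of the weighted plane $\pp(7,5,1)$. We construct a curve in this plane on which a thickening of that scheme is torsion modulo the hyperplane class. This yields two weighted forms in $x,y,z$. Moreover, the torsion condition holds transversally, and this lets us lift the forms, one degree at a time, to generators of a multiple structure on the cone along the $w$-axis. Classical arguments then produce two global equations.

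The general criterion is Theorem~\ref{descent}. The results on curves are Theorem~\ref{leading}, Theorem~\ref{monomial} and Theorem~\ref{quartics}.

The first section has two parts. One adapts the constructions of Ferrand and Serre to our needs, and the other fixes notation for weighted planes and blowups. The second section constructs the torsion divisor. Its model is the Tate curve $\CC^*/\sigma^{n\mathbb Z}$, on which the point $\sigma$ has order $n$, and it uses Severi's argument for the independence of nodes. For abelian schemes, torsion values of sections are studied through the Betti map in \cite{ACZ}; our curves are in general singular, so we argue directly. The third section contains the criterion and its applications.

\section{Terminology}

\subsection{Generalities on arithmetic rank}

All proofs are carried out over $\CC$. This suffices for an arbitrary algebraically closed field $k$ of characteristic zero. Indeed, an ideal $I$ in a polynomial ring over $k$ is defined over a countable algebraically closed subfield $k_0$, which embeds in $\CC$. Once $l$ and the degrees of all polynomials involved are fixed, the inclusions $I^l\subset(F,G)\subset I$ amount to finitely many polynomial equations over $k_0$. If these have a solution in $\CC$, they have one in $k_0$.

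A {\em diagonal group} is a finite group acting on a polynomial ring by multiplying the variables by roots of unity. We use the theorem of Quillen and Suslin \cite{Qui,Sus} that finitely generated projective modules over a polynomial ring are free. We also use its equivariant form, due to Masuda, Moser-Jauslin and Petrie \cite{MMP}: such a module with a compatible action of a diagonal group has a basis of semi-invariant elements. Nontrivial groups are needed only for Theorem~\ref{quartics}.

The next lemma combines Ferrand's doubling \cite{Fer1} with Serre's construction \cite{Ser}.

\begin{Lemma}\label{doubling}
Let $R$ be a polynomial ring over $\CC$, let $x\in R$, and let $J\subset R$ be an ideal of pure codimension $2$. Suppose that $F,G,G'\in J$ satisfy, for every prime $\fp\supset J$,
$$J_\fp=(F,G)_\fp\ \text{ if } x\in\fp,\qquad J_\fp=(F,G')_\fp\ \text{ if } x\notin\fp .$$
Then $V(J)$ is the zero set of two polynomials. If a diagonal group preserves $J$ and fixes $x,F,G,G'$, the two polynomials can be taken invariant.
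\end{Lemma}
\demo
Set $\bar R=R/J$. The $\bar R$-module $J/J^2$ is projective of rank $2$, and $F$ is part of a basis at every prime. Hence $J/J^2\simeq\bar R\oplus L$, where $L=J/(J^2,F)$ is invertible.

The module $L/xL$ is generated by $G$. Lift the dual generator to $\sigma_1\in L^{-1}$. Since $L_x$ is generated by $G'$, there is also $\sigma_2\in L^{-2}$ generating $L^{-2}_x$. The map $(\sigma_1,\sigma_2):\bar R\oplus L\to L^{-1}$ is then surjective. Let $K$ be the kernel of the induced map $J\to L^{-1}$. Locally $J=(u,v)$ and $K=(u,v^2)$, so $K$ is a local complete intersection with the same radical as $J$. In the exact sequence
$$0\to J^2/JK\to K/JK\to K/J^2\to0$$
the outer terms are $L^{-2}$ and $L^2$. Thus $\bigwedge^2(K/JK)$ is free over $\bar R$. Since $J/K$ is nilpotent, $\bigwedge^2(K/K^2)$ is free over $R/K$. Its dual is ${\rm Ext}^2_R(R/K,R)\simeq{\rm Ext}^1_R(K,R)$, which is therefore cyclic. A generator gives an extension
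$$0\to R\to E\to K\to0$$
in which $E$ has projective dimension at most one and ${\rm Ext}^1_R(E,R)=0$. So $E$ is projective of rank $2$, hence free, and $K$ is generated by two elements.

In the presence of a group, the splitting, the elements $\sigma_1,\sigma_2$ and the generator of ${\rm Ext}^1_R(K,R)$ can be chosen invariant, by averaging the lifts used above. The extension is then equivariant, and $K$ has two semi-invariant generators. Suitable powers of them are invariant.
\qed

\subsection{Weighted planes and birational maps}\label{weights}

Fix coprime positive integers $m_1,m_2$, and set $m_3=1$ and $h=m_1m_2$. Let $U=\CC[x,y,z]$ be graded by giving the variables the degrees $m_1,m_2,m_3$, and let $P={\rm Proj}\,U$. We write $o=(1:0:0)$ and $o'=(0:1:0)$. The following facts are standard (see, e.g., \cite{CLS}).

\begin{itemize}
\item $P$ is a normal projective toric surface. Away from $o,o'$ it is smooth and $\OO_P(1)$ is invertible.
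\item ${\rm Pic}\,P$ is generated by the very ample sheaf $H=\OO_P(h)$, and $H^1(P,H^j)=0$ for every $j\in\mathbb Z$.
\item One has $H\cdot H=h$ and $-K_P\cdot H=m_1+m_2+1$. Hence a curve $\Gamma$ defined by a section of $H^a$ satisfies
\begin{equation}\label{genus}
2p_a(\Gamma)-2=a^2h-a(m_1+m_2+1).
\end{equation}
\end{itemize}

Let $R=U[\ww]$, where $\ww$ is a finite set of variables of degree $0$. The {\em initial form} of a nonzero element of $R_x$ is its nonzero homogeneous component of lowest degree. Put
$$A=(R_x)_{\geq0}.$$
The inclusion $R\subset A$ is birational; it is a chart of the weighted blowup of $V(x,y,z)$. This chart has a smooth cover, with coordinate ring $R'=\CC[\xi,y',z',\ww]$, given by
\begin{equation}\label{cover}
x=\xi^{m_1},\qquad y=\xi^{m_2}y',\qquad z=\xi z'.
\end{equation}
The grading is by the exponent of $\xi$. Let an $m_1$th root of unity $\omega$ multiply $\xi,y',z'$ by $\omega^{-1},\omega^{m_2},\omega$ and fix $\ww$. Inspection of monomials shows that the rings of invariants of $R'$ and $R'_\xi$ are $A$ and $R_x$.

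\section{Torsion divisors in a weighted plane}

Throughout this section, $f_0,g_0\in(U_x)_0$ are functions on the affine chart $x\neq0$ of $P$ whose common zero set is $\{o\}$. They define a subscheme $Z\subset P$, whose length we denote by $\delta$. We put $I_0=(f_0,g_0)U_x$. We work in the analytic topology, and $\exp$ denotes the map $H^1(\OO)\to H^1(\OO^*)$. On an integral projective curve its image consists of the line bundles of degree zero.

\subsection{A family of nodal curves}

Fix a general curve $\Gamma'\supset Z$ defined by a section of a high power of $H$. By Bertini's theorem, $\Gamma'$ is integral, is smooth away from $o$, and misses $o'$. Its local equation at $o$ and $g_0$ generate $\II_Z$, so $Z$ is a Cartier divisor on $\Gamma'$. Let $\pi$ be the arithmetic genus of $\Gamma'$.

We first map $\Gamma'$ back to $P$ in such a way that a multiple of $Z$ becomes equivalent to the pullback of $H$. The price is that the image has nodes.

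\begin{Lemma}\label{nodal}
For every sufficiently large multiple $k$ of $h$, there are a ball $\Lambda$ around $0$ in $H^1(\Gamma',\OO)$ and a holomorphic family of morphisms $\phi_\lambda:\Gamma'\to P$, $\lambda\in\Lambda$, with the following properties.
\begin{enumerate}
\item[{\rm(i)}] $\phi_\lambda$ immerses $\Gamma'\setminus\{o\}$ in $P\setminus\{o,o'\}$, and is injective there except for finitely many transverse double points.
\item[{\rm(ii)}] Near $o$, $\phi_\lambda$ is the restriction of an automorphism of the germ $(P,o)$ that depends holomorphically on $\lambda$ and is congruent to the identity modulo $\II_Z^2$.
\item[{\rm(iii)}] $\OO_{\Gamma'}(kZ)\otimes\phi_\lambda^*H^{-1}\simeq\exp(\lambda)$.
\item[{\rm(iv)}] Use {\rm(iii)} to trivialize $\phi_0^*H$ on $\Gamma'\setminus\{o\}$. At each double point $q$ of $\phi_0$, the two resulting trivializations of the fiber of $H$ differ by a factor $\sigma_q$ with $|\sigma_q|\neq1$.
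\end{enumerate}
\end{Lemma}
\demo
The degree of $\OO_{\Gamma'}(kZ)\otimes H^{-1}$ is divisible by $h$, and ${\rm Pic}^0\,\Gamma'$ is a divisible group. So we may fix a line bundle $\MM$ on $\Gamma'$ and an isomorphism
\begin{equation}\label{root}
H\otimes\MM^h\simeq\OO_{\Gamma'}(kZ).
\end{equation}
The degree of $\MM$ tends to infinity with $k$. Let $\tau$ generate $\MM$ at $o$. Write $X_1,X_2,X_3$ for $x,y,z$, and set $\FF_i=\OO_P(m_i)|_{\Gamma'}\otimes\MM^{m_i}$. Let $\mathcal S$ be the affine space of triples $Y=(Y_1,Y_2,Y_3)$ such that
$$Y_i\in H^0(\Gamma',\FF_i),\qquad Y_i\equiv\tau^{m_i}X_i\pmod{\II_Z^2\FF_i}.$$

Let $W$ be an effective divisor of degree at most $4$ on $\Gamma'\setminus\{o\}$. Multiplication by $X_i$ embeds $\MM^{m_i}(-2Z-W)$ in $\II_Z^2\II_W\FF_i$ with cokernel of finite length. For large $k$, independently of $W$, the first sheaf has no $H^1$, and hence neither has the second. Therefore $\mathcal S$ is nonempty. Moreover, the values of $Y\in\mathcal S$ at any three distinct points of $\Gamma'\setminus\{o\}$ can be prescribed arbitrarily, and so can its $1$-jets at any two.

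Away from $o$, a local trivialization of $\OO(1)\otimes\MM$ turns $Y$ into a map to $\CC^3$. Let $\phi=(Y_1:Y_2:Y_3)$ be the induced map to $P$. For fixed distinct points $p,p',p''\neq o$, the conditions below have the indicated codimensions in $\mathcal S$. In all rows but the first we assume that the values of $Y$ lie off the axes.
$$
\begin{array}{lc}
Y(p)\text{ lies on a coordinate axis}&2\\
d\phi(p)=0&2\\
\phi(p)=\phi(p')&2\\
\phi(p)=\phi(p'),\text{ with a common tangent}&3\\
\phi(p)=\phi(p')=\phi(p'')&4
\end{array}
$$
Letting the points vary, we see that (i) holds for general $Y$.

Near $o$, lift $Y_i/\tau^{m_i}$ to an element of $X_i+\II_Z^2\OO_P(m_i)$. These lifts define a map $(P,o)\to(P,o)$ that extends $\phi$ and is congruent to the identity modulo $\II_Z^2$. It is the identity on the Zariski cotangent space, hence an automorphism. This is (ii). Substituting $Y$ in the forms of degree $h$ gives $\phi^*H\simeq H\otimes\MM^h$, which is (iii) for $\lambda=0$.

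For (iv), consider the triples $(Y,p,p')$ such that $Y$ satisfies (i), $p\neq p'$ and $\phi(p)=\phi(p')$. They form a smooth variety of dimension $\dim\mathcal S$. On it, the factor in question is the holomorphic function
$$\sigma=\ell(Y)(p)/\ell(Y)(p'),$$
where $\ell\in U_h$ does not vanish at $\phi(p)$, and $\ell(Y)$ is regarded as a function through (\ref{root}). We can keep $Y(p')$ fixed and multiply each $Y_i(p)$ by $c^{m_i}$, for $c$ near $1$. This multiplies $\sigma$ by $c^h$, so $\sigma$ is nowhere locally constant. The locus $|\sigma|=1$ thus has real dimension less than $2\dim\mathcal S$, and its image in $\mathcal S$ has measure zero. Choose $Y$ outside this image and put $\phi_0=\phi$.

Finally, replace $\MM$ by $\MM\otimes\exp(-\lambda/h)$ and extend $\tau$ holomorphically in $\lambda$. By the vanishing of $H^1$ above, the spaces $\mathcal S$ form an affine bundle, so $Y$ extends holomorphically too. Properties (ii) and (iii) follow as before, and (i) persists for small $\lambda$.
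\qed

\subsection{The trick of opening the nodes}

By (iv), the divisor $Z$ is not torsion modulo $H$ on the nodal curve. It becomes torsion when each node is smoothed by an amount of the order of $\sigma_q^{\pm n}$, with $n$ large.

\begin{Proposition}\label{torsion}
There are forms $F_0,G_0\in U$ of degrees $d_1\leq d_2$, an integer $N\geq1$ and an element $T_0\in(U_x)_{d_2-d_1}$ with the following properties.
\begin{enumerate}
\item[{\rm(a)}] The common zero set of $F_0,G_0$ in $P$ is $\{o\}$, and $z$ does not divide $F_0$. The local equation of $F_0$ at $o$ and $g_0$ generate $\II_Z$.
\item[{\rm(b)}] The ideal $J_0:=(F_0,G_0)U_x$ equals $(F_0)+I_0^N$, and $G_0-T_0F_0\in I_0^N$.
\item[{\rm(c)}] $(U_x)_{d_2}=U_{d_2}+T_0\,(I_0\cap U)_{d_1}+(J_0)_{d_2}$.
\end{enumerate}
The degrees $d_1,d_2$ are multiples of $h$, and can be taken to be arbitrarily large multiples of any given positive integer.
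\end{Proposition}
\demo
Apply Lemma~\ref{nodal} with $k$ large and divisible, and set $\Gamma=\phi_0(\Gamma')$. By (i) and (ii), $\Gamma$ is an integral Cartier divisor on $P$, and its local equation at $o$ and $g_0$ generate $\II_Z$. It is defined by a section $b_0$ of some $H^a$. Property (iii) gives $ah=k\delta$; we call this number $d_1$. Let $Q$ be the set of double points of $\phi_0$, so that $|Q|=p_a(\Gamma)-\pi$.

Let $B$ be a small ball around $b_0$ in $H^0(P,\II_Z\otimes H^a)=(I_0\cap U)_{d_1}$, to be shrunk as needed. Let $\XX\subset P\times B$ be the corresponding flat family of curves $\Gamma_b$. Then $Z\times B$ is a Cartier divisor on $\XX$, with local equation $g_0$. The line bundle
$$\LL=\OO_\XX(k(Z\times B))\otimes H^{-1}$$
has degree zero on $\Gamma$.

\smallskip

{\bf (1)} {\em Smoothing parameters.}
By the Morse lemma with parameters, near $q\in Q$ there are relative coordinates $u,v$, with $|u|,|v|<2$, in which $\XX$ has equation
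$$uv=\epsilon_q(b).$$
The function $\epsilon_q$ vanishes at $b_0$. Its differential there is a nonzero multiple of evaluation at $q$.

These differentials are linearly independent. Indeed, let $\mathcal G=H^a|_\Gamma(-Z)$. The sheaf $\II_Q\mathcal G$ is the direct image of a line bundle on $\Gamma'$, whose degree by (\ref{genus}) is
$$a^2h-\delta-2|Q|=a(m_1+m_2+1)-\delta+2\pi-2 .$$
This exceeds $2\pi-2$ for large $k$. Hence $H^1(\II_Q\mathcal G)=0$, and sections of $\mathcal G$ take arbitrary values on $Q$. They lift to sections of $\II_Z\otimes H^a$ because $H^1(P,\OO_P)=0$.

\smallskip

{\bf (2)} {\em Logarithms.}
Cover $\XX$ by the {\em necks} $\{|u|,|v|<2\}$, one for each $q$, and by the complement of the sets $\{|u|,|v|\leq1\}$. The last open set meets the neck at $q$ in two disjoint families of annuli
$$A_q'=\{1<|u|<2\},\qquad A_q''=\{1<|v|<2\}.$$
There are no triple intersections. Let $e_q\in H^1(\XX,\OO)$ be the class of the cocycle that is $1$ on $A_q''$ and $0$ on all the other annuli. The restrictions of the $e_q$ to $\Gamma$ form a basis of the first term in
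$$0\to\CC^Q\to H^1(\Gamma,\OO)\to H^1(\Gamma',\OO)\to0 .$$
The spaces $H^1(\Gamma_b,\OO)$ form a vector bundle on $B$. Complete the $e_q$ to a frame of this bundle by adding $e_1',\dots,e_\pi'$.

By the exponential sequence and properness, a line bundle on $\XX$ of degree zero on $\Gamma$ has a logarithm in $H^1(\XX,\OO)$ after shrinking $B$. This logarithm can be chosen to extend any given one on $\Gamma$, since classes in $H^1(\Gamma,\mathbb Z)$ extend to a neighborhood of $\Gamma$. Now $\LL|_\Gamma$ is obtained from the trivial bundle on $\Gamma'$ by gluing with the factors $\sigma_q$. Thus
\begin{equation}\label{logL}
\LL=\exp\Bigl(\sum_q\alpha_qe_q+\sum_i\nu_ie_i'\Bigr),\qquad \nu_i(b_0)=0,\quad \exp\alpha_q(b_0)=\sigma_q^{\pm1},
\end{equation}
with $\alpha_q,\nu_i$ holomorphic on $B$. Interchanging $u$ and $v$ changes the sign of $e_q$. So by Lemma~\ref{nodal}(iv) we may assume that ${\rm Re}\,\alpha_q\leq-\gamma$ on $B$ for all $q$, with $\gamma>0$.

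Let $\NN$ be the line bundle on $\XX$ given by the cocycle $u^{-1}$ on each $A_q'$ and $v$ on each $A_q''$. The two branches at a node contribute opposite degrees, so $\NN$ has degree zero on $\Gamma$. Write
\begin{equation}\label{logN}
\NN=\exp\Bigl(\sum_q\beta_qe_q+\sum_i\mu_ie_i'\Bigr),
\end{equation}
with $\beta_q,\mu_i$ holomorphic and bounded on $B$. Near a point of $B$ where no $\epsilon_q$ vanishes, $u$ is a unit on each neck. Multiplying by it turns the cocycle of $\NN$ into $1$ on $A_q'$ and $\epsilon_q$ on $A_q''$. Near such a point we therefore also have
\begin{equation}\label{period}
\NN\simeq\exp\Bigl(\sum_q(\log\epsilon_q)\,e_q\Bigr),
\end{equation}
for any branches of the logarithms.

\smallskip

{\bf (3)} {\em The map $(\epsilon,\nu):B\to\CC^Q\times\CC^\pi$ is a submersion at $b_0$.}
By Lemma~\ref{nodal}(i) and (ii), the curves $\phi_\lambda(\Gamma')$ form a holomorphic family of Cartier divisors containing $Z$. After shrinking $\Lambda$, their equations give a holomorphic map $\lambda\mapsto b(\lambda)\in B$ with $b(0)=b_0$. The nodes persist in this family, so $\epsilon_q(b(\lambda))=0$.

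The preimage of a neck under $\phi_\lambda$ is a disjoint union of two discs, whence $\phi_\lambda^*e_q=0$. Pulling back (\ref{logL}) and using Lemma~\ref{nodal}(iii), we find
$$\sum_i\nu_i(b(\lambda))\,\phi_\lambda^*e_i'=\lambda,$$
because both sides are continuous logarithms of the same bundle and vanish at $\lambda=0$. Hence $\lambda\mapsto\nu(b(\lambda))$ has invertible differential at $0$. So $d\nu$ is surjective on the kernel of $d\epsilon$, while $d\epsilon$ is surjective by (1).

\smallskip

{\bf (4)} {\em The torsion point.}
As $n\to\infty$, the holomorphic maps
$$\Theta_n=\bigl(\epsilon_q-\exp(n\alpha_q+\beta_q),\ \ \nu_i+\mu_i/n\bigr)_{q,i}$$
converge uniformly on $B$ to $(\epsilon,\nu)$. By (3), for every large $n$ the map $\Theta_n$ has a zero $b_n$ at which it is a submersion, and we can take $b_n\to b_0$. Fix a large and divisible $n\geq a$.

No $\epsilon_q$ vanishes at $b_n$. Choose the branch of $\log\epsilon_q$ that agrees there with $n\alpha_q+\beta_q$. Formulas (\ref{logL}), (\ref{logN}) and (\ref{period}) give, near $b_n$,
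$$\LL^n\simeq\exp\theta,\qquad
\theta=\sum_q(n\alpha_q+\beta_q-\log\epsilon_q)\,e_q+\sum_i(n\nu_i+\mu_i)\,e_i' .$$
Each coefficient of $\theta$ is a unit times the corresponding component of $\Theta_n$. Put $\Gamma_0=\Gamma_{b_n}$. We conclude that $\theta(b_n)=0$ and that
\begin{equation}\label{onto}
d\theta:(I_0\cap U)_{d_1}\longrightarrow H^1(\Gamma_0,\OO)\quad\text{is surjective.}
\end{equation}

Let $F_0$ be the form $b_n$, and set $N=nk$ and $d_2=nh$. Since $b_0$ is not divisible by $z$, neither is $F_0$. We have shown that $\OO_{\Gamma_0}(NZ)\simeq H^n|_{\Gamma_0}$. The canonical section lifts to a form $G_0\in U_{d_2}$, because $H^1(P,H^{n-a})=0$. Thus $F_0,G_0$ define the divisor $NZ$ of $\Gamma_0$. This proves (a) and (b), for a suitable $T_0$.

\smallskip

{\bf (5)} {\em The differential.}
Let $\dot F\in(I_0\cap U)_{d_1}$, and consider the curve $F_0+\varepsilon\dot F=0$ over $\CC[\varepsilon]/(\varepsilon^2)$. The element $G_0-T_0F_0$ lies in $I_0^N$ and defines $NZ$ on $\Gamma_0$ near $o$. Hence it also defines $NZ$ near $o$ on the deformed curve, where it equals $G_0+\varepsilon T_0\dot F$. Away from $o$, the form $G_0$ trivializes $H^n$ on the deformed curve. So, up to inversion, $\LL^n$ is given there by the transition function
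$$1+\varepsilon\,T_0\dot F/G_0$$
on a punctured neighborhood of $o$. This says that $d\theta(\dot F)=\pm\partial(T_0\dot F)$, where $\partial$ is the connecting map of
$$0\to\OO_{\Gamma_0}\stackrel{G_0}{\longrightarrow}H^n|_{\Gamma_0}\to H^n|_{NZ}\to0 .$$
The source of $\partial$ is $(U_x/J_0)_{d_2}$, and its kernel is the image of $U_{d_2}$. Therefore (\ref{onto}) gives (c).
\qed

\medskip

Because $z$ has degree one, assertion (c) propagates to all higher degrees.

\begin{Corollary}\label{alldegrees}
If $d_1$ is large enough, then for every $j\geq0$
\begin{align}
(U_x)_{d_1+j}&=U_{d_1+j}+(I_0)_{d_1+j},\label{first}\\
(U_x)_{d_2+j}&=U_{d_2+j}+T_0\,(I_0\cap U)_{d_1+j}+(J_0)_{d_2+j}.\label{second}
\end{align}
\end{Corollary}
\demo
Let $\fn=(x,y,z)\subset U$. The element $x$ is a parameter of the one-dimensional ring $U/(I_0\cap U)$. Hence $U_x/(U+I_0)=H^1_\fn(U/(I_0\cap U))$, and this module vanishes in large degrees. This proves (\ref{first}).

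Similarly, $E:=U_x/(U+J_0)$ equals $H^1_\fn(U/(F_0,G_0))$. With $\bar U=U/(F_0)$, there is an exact sequence
$$0\to E\to H^2_\fn(\bar U)(-d_2)\to H^2_\fn(\bar U).$$
The last module vanishes in degrees greater than $d_1-m_1-m_2-1$. Thus $E_{d_2+j}=H^2_\fn(\bar U)_j$ for $j\geq0$. Since $\dim\bar U/z\bar U=1$, multiplication by $z$ is surjective on $H^2_\fn(\bar U)$. It follows that $E_{d_2+j}=z^jE_{d_2}$, and (\ref{second}) is a consequence of Proposition~\ref{torsion}(c).
\qed

\section{Ideals of arithmetic rank two}

\subsection{Descent along a weighted blowup}

We keep the notation of Section~\ref{weights}. Thus $x,y,z$ have degrees $m_1,m_2,1$, with $m_1,m_2$ coprime, and the variables $\ww$ have degree $0$.

\begin{Theorem}\label{descent}
Let $f,g\in R_x$, and let $X^\circ$ be their common zero set in ${\rm Spec}\,R_x$. Assume the following.
\begin{enumerate}
\item[{\rm(i)}] The initial forms of $f$ and $g$ do not involve $\ww$, and their common zero set in ${\rm Spec}\,U_x$ is $V(y,z)$.
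\item[{\rm(ii)}] The functions $y^{m_1}/x^{m_2}$ and $z^{m_1}/x$ on $X^\circ$ are integral over $\CC[x,\ww]$.
\end{enumerate}
Then the closure $X$ of $X^\circ$ in ${\rm Spec}\,R$ equals $X^\circ\cup V(x,y,z)$, and it is the zero set of two polynomials.

\smallskip

\noindent{\sc Supplement}: Let $\Xi$ be a diagonal group, each element of which multiplies $x,y,z$ by $\omega^{m_1},\omega^{m_2},\omega$ for some $\omega$. If $f,g$ are semi-invariant under $\Xi$, the two polynomials can be taken invariant.
\end{Theorem}
\demo
Raise $f$ and $g$ to the power $m_1$ and divide by suitable powers of $x$. We may then assume that their initial forms $f_0,g_0$ have degree zero, so that $f,g\in A$. Elements of $(U_x)_0$ are fixed by $\Xi$, hence so are $f$ and $g$. Put $I=(f,g)A$.

Take $F_0,G_0,T_0,N$ as in Proposition~\ref{torsion} and Corollary~\ref{alldegrees}, with $d_1,d_2$ divisible by $|\Xi|$. Set $e=d_1/m_1$. Then $F_0,G_0,T_0$ and $x^e$ are invariant. Each choice below solves linear conditions with invariant data, so it can be made invariant by averaging. We do this without further mention.

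\smallskip

{\bf (1)} {\em Finiteness.}
By (i), the zero set of $f,g,\xi$ in ${\rm Spec}\,R'$ is $V(\xi,y',z')$, which has codimension $3$. So no component of $V(I)$ lies in $x=0$. The ring $A$ is finite over $\CC[x,\,y^{m_1}/x^{m_2},\,z^{m_1}/x,\,\ww]$. Hence (ii) implies that $A/I^{N+1}$ is finite over $\CC[x,\ww]$. In particular, $V(I)$ has pure codimension $2$, its image in ${\rm Spec}\,R$ is $X$, and $X\cap V(x)=V(x,y,z)$.

Since $A_x=R_x$, finiteness also gives $x^lA\subset R+I^{N+1}$ for some $l$. Moreover, $A_{\geq im_1}=x^iA$ for all $i\geq 0$. So there is a multiple $M>d_2$ of $|\Xi|$ such that
\begin{equation}\label{tail}
A_{\geq M}\subset R_{>d_2}+I^{N+1}.
\end{equation}

{\bf (2)} {\em Lifting the forms.}
Write $F_0=x^e(c_1f_0+c_2g_0)$ with $c_1,c_2\in(U_x)_0$. By Proposition~\ref{torsion}(a), $c_1(o)\neq0$. Write $G_0-T_0F_0$ as a form of degree $N$ in $f_0,g_0$, with coefficients in $(U_x)_{d_2}$. Replacing $f_0,g_0$ by $f,g$ in these expressions, we obtain
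$$\hat F=x^e(c_1f+c_2g),\qquad \hat G=T\hat F+r,$$
where $T=T_0$ and $r\in A_{\geq d_2}I^N$. Their initial forms are $F_0$ and $G_0$.

We now correct $c_1,c_2,T,r$ by terms of higher degree. Let $j\geq1$. Suppose that the components of $\hat F$ of degree less than $d_1+j$, and those of $\hat G$ of degree less than $d_2+j$, belong to $R$. The following two operations leave these components unchanged.
\begin{itemize}
\item Adding elements of $A_j$ to $c_1,c_2$ changes $\hat F_{d_1+j}$ by an arbitrary $\dot F\in(I_0)_{d_1+j}[\ww]$, and changes $\hat G_{d_2+j}$ by $T_0\dot F$.
\item Adding an element of $A_{d_2-d_1+j}$ to $T$ and an element of $A_{d_2+j}I^N$ to $r$ changes $\hat G_{d_2+j}$ by an arbitrary element of $(J_0)_{d_2+j}[\ww]$.
\end{itemize}
By (\ref{first}), applied to the coefficient of each monomial in $\ww$, we can arrange that $\hat F_{d_1+j}\in R$. By (\ref{second}), we can then arrange that $\hat G_{d_2+j}\in R$, using a further $\dot F$ that lies in $R$. After $M$ steps, all components of $\hat F$ and $\hat G$ of degree less than $M$ are polynomials.

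\smallskip

{\bf (3)} {\em A multiple structure on $X$.}
The element $c_1$ has no zero on $V(I,x)$, so it is invertible modulo $I^{N+1}+x^MA$. Choose $c\in A$ with $c_2\equiv c_1c$ modulo this ideal, and put
$$\tilde f=c_1f+(c_1c+x^M)g .$$
The two coefficients generate $(c_1,x^M)$, which is the unit ideal modulo $I$. Hence there is $\tilde g\in I$ with $I=(\tilde f,\tilde g)+I^2$. At the primes containing $I$, the ideal $(\tilde f)+I^N$ is therefore generated by $\tilde f$ and $\tilde g^N$. Define
$$J=\bigl((\tilde f)+I^N\bigr)R_x\cap R .$$
Then $V(J)=X$.

The elements $x^e\tilde f$ and $Tx^e\tilde f+r$ are congruent to $\hat F$ and $\hat G$ modulo $I^{N+1}+A_{\geq M}$. By step (2) and the inclusion (\ref{tail}), there are $F,G\in R$, with initial forms $F_0,G_0$, such that
\begin{equation}\label{congruences}
F\equiv x^e\tilde f,\qquad G\equiv Tx^e\tilde f+r\pmod{I^{N+1}}.
\end{equation}
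In particular, $F,G\in J$.

\smallskip

{\bf (4)} {\em Local generators.}
We claim that the initial form of every nonzero $p\in J$ lies in $(F_0,G_0)R$. The ideal $J'=((\tilde f)+I^N)R'$ is a local complete intersection with no component in $\xi=0$. So $\xi$ is a nonzerodivisor modulo $J'$. Write $p=\xi^ip'$ with $p'\in R'\setminus\xi R'$; then $p'\in J'$. Reducing modulo $\xi$ shows that the initial form of $p$ lies in $J_0R'_\xi\cap R_x=(F_0,G_0)R_x$. By Proposition~\ref{torsion}(a), $F_0,G_0,x$ is a regular sequence, and the claim follows.

Applying the claim repeatedly gives $J\subset(F,G)+R_{\geq i}$ for every $i$. A prime $\fp\supset(J,x)$ contains $x,y,z$, so Krull's intersection theorem yields $J_\fp=(F,G)_\fp$.

Finally, let $G'\in J$ be the product of $\tilde g^N$ with a sufficiently large invariant power of $x$. If $\fp\supset J$ and $x\notin\fp$, then $J_\fp=(\tilde f,\tilde g^N)$ and $I^{N+1}R_\fp\subset\fp J_\fp$. By (\ref{congruences}) and Nakayama's lemma, $J_\fp=(F,G')_\fp$. Now Lemma~\ref{doubling}, with $x^{|\Xi|}$ in place of $x$, completes the proof.
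\qed

\begin{Example}\rm
The surface $(x,y,z,w)=(u^2,u^3,tu,t)$ in $\CC^4$ is not Cohen--Macaulay at the origin. Take $(m_1,m_2)=(5,7)$, $f=y^2-x^3$ and $g=z-wy/x$. The initial forms are $y^2$ and $z$, while $y^5/x^7=u$ and $z^5/x=t^5u^3$ are integral over $\CC[x,w]$. Hence the surface is a set-theoretic complete intersection.
\end{Example}

\subsection{Monomial curves}

We identify the open set $x\neq0$ of $\pp^3$ with the affine space with coordinates $y,z,w$. In the next statement, the {\em leading form} of a polynomial is its component of highest weighted degree.

\begin{Theorem}\label{leading}
Give $y,z,w$ positive integer weights $a\leq b<d$. Let $\varphi,\psi\in\CC[y,z,w]$ be polynomials whose leading forms, together with $w$, form a system of parameters. Let $C\subset\pp^3$ be the closure of $V(\varphi,\psi)$. Then the homogeneous ideal of $C$ has arithmetic rank two.
\end{Theorem}
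\demo
Set
$$c=2a,\qquad m_1=cb+1,\qquad m_2=c(b-a)+1,\qquad l=c(d-b)-1>0 .$$
A common divisor of $m_1$ and $m_2$ divides $2a^2$, whereas $m_1\equiv1\pmod{2a}$. So $m_1$ and $m_2$ are coprime. The part of the cone over $C$ where $x\neq0$ is defined by
$$f=\varphi(y/x,z/x,w/x),\qquad g=\psi(y/x,z/x,w/x).$$
In the coordinates (\ref{cover}) we have
$$y/x=\xi^{-ca}y',\qquad z/x=\xi^{-cb}z',\qquad w/x=\xi^{-cd}(\xi^lw).$$
Let $\varphi^*,\psi^*\in\CC[s,y,z,w]$ be the weighted homogenizations of $\varphi,\psi$, with $s$ of weight one. Up to powers of $\xi$, the elements $f$ and $g$ are
$$\varphi^*(\xi^c,y',z',\xi^lw),\qquad\psi^*(\xi^c,y',z',\xi^lw).$$
Modulo $\xi$ these are the leading forms evaluated at $(y',z',0)$. This gives condition (i) of Theorem~\ref{descent}. Since $\varphi^*,\psi^*,s,w$ form a system of parameters, $\CC[s,y,z,w]/(\varphi^*,\psi^*)$ is finite over $\CC[s,w]$. Hence $y'$ and $z'$ are integral over $\CC[\xi,w]$ on the preimage of $X^\circ$, which gives condition (ii).
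\qed

\begin{Theorem}\label{monomial}
Let $k$ be an algebraically closed field of characteristic zero, and let $0<a<b<d$ be integers. The ideal of the curve
$$(s^d:s^{d-a}t^a:s^{d-b}t^b:t^d)\subset\pp^3_k$$
is the radical of an ideal of $k[x,y,z,w]$ generated by two polynomials. In particular, this holds for Macaulay's quartic.
\end{Theorem}
\demo
We may assume that $k=\CC$ and $\gcd(a,b,d)=1$. By the explicit construction of Bresinsky \cite{Bre} and Valla \cite{Val}, the affine curve $(t^a,t^b,t^d)$ is the zero set of two polynomials $\varphi,\psi$ that are homogeneous for the weights $a,b,d$. The curve meets $w=0$ only at the origin, so Theorem~\ref{leading} applies. For Macaulay's quartic one simply takes $\varphi=z-y^3$ and $\psi=w-y^4$.
\qed

\medskip

The method does not depend on a torus action on the curve.

\begin{Corollary}\label{graphs}
Let $p_1,p_2\in\CC[t]$ satisfy $1<\deg p_1<\deg p_2$. Then the ideal of the closure in $\pp^3$ of the curve $(t,p_1(t),p_2(t))$ has arithmetic rank two.
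\end{Corollary}
\demo
Apply Theorem~\ref{leading} to $z-p_1(y)$ and $w-p_2(y)$, with weights $1$, $\deg p_1$ and $\deg p_2$.
\qed

\subsection{Smooth rational quartics}

For a general rational quartic we apply Theorem~\ref{descent} twice.

\begin{Theorem}\label{quartics}
Over an algebraically closed field of characteristic zero, the ideal of every smooth rational quartic curve in $\pp^3$ has arithmetic rank two.
\end{Theorem}
\demo
We work over $\CC$. The curve is given by a hyperplane $V$ in the space of binary quartics. Any such hyperplane contains a nonzero fourth power, say $s^4$. Since $V$ defines an embedding, the orders of vanishing of its elements at $s=0$ are either $0,1,3,4$ or $0,1,2,4$. In the first case Corollary~\ref{graphs} applies.

In the second case, after adding a multiple of $s$ to $t$, we can write the curve as
$$(x:y:z:w)=(s^4:\ s^2t^2:\ st^3+\alpha s^3t:\ t^4+\beta s^3t).$$
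If $\beta=0$, the curve is singular at the image of $t^2=-\alpha s^2$. So we may rescale and assume that $\beta=1$. Where $x\neq0$, the cone is then defined by
$$(wx-y^2)^2=x^3y,\qquad x^2z=(wx-y^2)(y+\alpha x).$$
Make the substitution (\ref{cover}) with $(m_1,m_2)=(9,4)$, and put $\eta=\xi w-y'^2$. Up to powers of $\xi$, the equations become
$$f'=\eta^2-\xi^{15}y',\qquad g'=z'-\xi^{-7}\eta\,(y'+\alpha\xi^5).$$
On their common zero set one has
\begin{equation}\label{square}
z'^2=\xi y'(y'+\alpha\xi^5)^2 .
\end{equation}

First regard $\xi,\eta,z',y'$ as independent variables of degrees $17,125,1,0$. The initial forms of $f',g'$ are $\eta^2$ and $z'$, because $250<15\cdot17$ and $1<125-7\cdot17$. By $f'=0$ and (\ref{square}), the squares of $\eta^{17}/\xi^{125}$ and $z'^{17}/\xi$ are polynomials in $\xi,y'$. So both hypotheses of Theorem~\ref{descent} hold.

Let a ninth root of unity $\omega$ multiply $\xi,\eta,z',y'$ by $\omega^{-1},\omega^8,\omega,\omega^4$. The elements $f',g'$ are semi-invariant. Since $17\equiv-1$ and $125\equiv8$ modulo $9$, the Supplement applies. We obtain invariant polynomials $F_1,G_1\in\CC[\xi,\eta,z',y']$ with zero set
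$$\{\xi\neq0,\ f'=g'=0\}\ \cup\ V(\xi,\eta,z').$$

Now substitute $\eta=\xi w-y'^2$ in $F_1,G_1$. This respects the group action, so we get two elements $f,g$ of the ring $A$ attached to $(m_1,m_2)=(9,4)$. They define the cone where $x\neq0$. Modulo $\xi$ they are $F_1(0,-y'^2,z',y')$ and $G_1(0,-y'^2,z',y')$. These do not involve $w$, and they vanish simultaneously only at $y'=z'=0$. Finally, $f'=0$ is a monic equation for $y'$ over $\CC[\xi,w]$, and then (\ref{square}) shows that $z'$ is integral as well. A second application of Theorem~\ref{descent} finishes the proof.
\qed

\begin{Remark}\rm
(1) Let $\fp\subset R=k[x,y,z,w]$ be the ideal of a curve as in Theorem~\ref{monomial} or Theorem~\ref{quartics}. We have produced a $\fp$-primary complete intersection. In particular, the cone carries a Cohen--Macaulay multiple structure, even when $R/\fp$ is not Cohen--Macaulay.

(2) By the results of \cite{HP2}, applied over the local ring $S$ of $R$ at the origin, the module $H^2_\fp(S)$ has codepth two and is an increasing union of cyclic submodules. For these curves, only the graded versions of those conditions can still fail.
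\end{Remark}

Two questions remain.

\begin{Question}\rm
(1) Does the ideal of every connected curve in $\pp^3$ have arithmetic rank two? Theorem~\ref{descent} requires a hyperplane that meets the cone along a single line, and a general curve of large degree has none.

(2) Can a homogeneous ideal be generated up to radical by fewer polynomials than forms? By Theorem~\ref{monomial}, either this happens for Macaulay's quartic in characteristic zero, or that curve is the intersection of two surfaces in $\pp^3$.
\end{Question}

\end{document}
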